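\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Coro}[theorem]{Corollary}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\ff}{\mathfrak f}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\title[Projectively equivalent sub-Riemannian metrics of arbitrary step]
{A short proof of Levi-Civita's type theorem for sub-Riemannian metrics on distributions of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

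\begin{abstract}
\emph{Levi-Civita (1896)} and \emph{Eisenhart (1923)} found the local normal forms of pairs of projectively and of affinely equivalent Riemannian metrics. \emph{Sinkule and Zelenko (2026)} carried these results over to sub-Riemannian metrics on step $2$ distributions, by a long combinatorial analysis of the minors of an infinite linear system. We give a short proof of their theorem in which the step plays no role. It therefore establishes the \emph{conjecture of Jean--Maslovskaya--Zelenko} for every bracket-generating distribution: near a stable point, the projectively equivalent pairs are exactly the generalized Levi-Civita pairs. The sub-Riemannian Eisenhart and Weyl theorems follow in the same generality. The proof compares the two symplectic forms on the common space of geodesics, as Matveev and Topalov did in the Riemannian case. A part of their relative spectrum can be computed from the two metrics alone. This part yields \emph{commuting quadratic Hamiltonians}, one for each eigendistribution, and their flows split the manifold.
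\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the local description of pairs of sub-Riemannian metrics with common geodesics. For step $2$ distributions such a description was recently obtained by Sinkule and Zelenko \cite{SZ}. We prove it by a much shorter argument, which applies to all bracket-generating distributions, equiregular or not (Theorems \ref{main} and \ref{affine} below). Beyond textbook material, the proof relies on one published fact about a single sub-Riemannian metric, the density of ample covectors (Theorem \ref{dense}).

\subsection{Sub-Riemannian metrics with the same geodesics}
All objects are of class $C^\infty$. Let $D\subset TM$ be a distribution, and let $D^r(q)$ be the span of the values at $q$ of the brackets of at most $r$ sections of $D$. We always assume that $D$ is \emph{bracket generating}, that is, $\bigcup_rD^r(q)=T_qM$ for all $q$. Step $2$ distributions satisfy $D^2=TM$.

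A \emph{sub-Riemannian metric} $g$ is a field of inner products on $D$. Its \emph{Hamiltonian} is the function $h(p)=\frac12\|p|_D\|^2$ on $T^*M$. The \emph{geodesics} of $g$ are the projections of the Pontryagin extremals of the energy, and they are of two kinds. The \emph{normal} ones come from the trajectories of the Hamiltonian field $\vec h$ in $\{h>0\}$. The \emph{abnormal} ones are determined by $D$ alone. We recall the equations in Section \ref{sec:orbital}.

\begin{Def}
Metrics $g_1,g_2$ on $D$ are \emph{projectively equivalent} on an open set if each geodesic of either metric in this set becomes a geodesic of the other after a change of parameter. They are \emph{affinely equivalent} if this change can always be taken affine.
\end{Def}

The \emph{transition operator} $S\colon D\to D$ is given by $g_2=g_1(S\,\cdot,\cdot)$. A point is \emph{stable} if the number $k$ of distinct eigenvalues of $S$ is constant near it. This number is lower semicontinuous, so the stable points form an open dense set. Near a stable point the eigenvalues $\lambda_1,\dots,\lambda_k$ are smooth positive functions, and the eigenspaces form mutually orthogonal distributions $D_1,\dots,D_k$. We put $m_i=\rank D_i$.

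\subsection{The Riemannian case}
For $D=TM$, Levi-Civita \cite{LC}, extending the work of Dini \cite{Dini} on surfaces, showed that near a stable point the projectively equivalent pairs are those given by formulas \eqref{LC1} and \eqref{LC2} below. Eisenhart \cite{Eis} showed that affinely equivalent pairs arise by rescaling the factors of a Riemannian product. The geodesic flows in Levi-Civita's theorem have quadratic first integrals. Matveev and Topalov \cite{MT,TM} explained their origin: the two metrics define two symplectic forms on the same space of geodesics, and the eigenvalues of one form relative to the other are functions on that space. A closely related idea is due to Tabachnikov \cite{Tab}.

\subsection{Generalized Levi-Civita pairs and the main results}
Jean, Maslovskaya and Zelenko \cite{JMZ19} adapted Levi-Civita's normal form to distributions.

\begin{Def}\label{def:LC}
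The metrics $g_1,g_2$ form a \emph{generalized Levi-Civita pair} near a stable point $q_0$ if a neighborhood of $q_0$ can be identified with a product $M_1\times\dots\times M_k$ in such a way that:
\begin{enumerate}
\item $D_i$ is a bracket-generating distribution on $M_i$, regarded as a subbundle of the $i$th summand of $TM_1\oplus\dots\oplus TM_k$;
\item each $M_i$ carries a sub-Riemannian metric $b_i$ on $D_i$ and a positive function $\mu_i$, which is constant if $m_i>1$, and the values of $\mu_1,\dots,\mu_k$ at $q_0$ are distinct;
\item with pullbacks to the product omitted from the notation,
\begin{gather}
g_1=\sum_i\gamma_ib_i,\qquad g_2=\sum_i\lambda_i\gamma_ib_i,\label{LC1}\\
\lambda_i=\frac1{\mu_i\,\mu_1\cdots\mu_k},\qquad
\gamma_i=\prod_{l\ne i}|\mu_l-\mu_i|.\label{LC2}
\end{gather}
\end{enumerate}
We denote by $\cF_i$ the foliation parallel to the factor $M_i$.
\end{Def}

The definition in \cite{SZ} is the same one, phrased in terms of the net of foliations $\cF_i$ and of their leaves through $q_0$. The conjecture originating in \cite{JMZ19} is that there are no other projectively equivalent pairs near a stable point. The following was known.
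\begin{enumerate}
\item Zelenko \cite{Z} treated contact and even-contact distributions.
\item In \cite{JMZ19}, generalized Levi-Civita pairs were shown to be projectively equivalent. For a nonconformal projectively equivalent pair, that paper also produced one nontrivial quadratic integral and a splitting of the nilpotent approximation at generic points.
\item The conformal case was settled in \cite{JMZ21} under assumptions on complex abnormal extremals.
\item Lin and Zelenko \cite{LZ} proved the affine version for step $2$ distributions with $\ad$-surjective Tanaka symbols.
\item Sinkule and Zelenko \cite{SZ} proved both versions for all step $2$ distributions.
\end{enumerate}

The main theorems of \cite{SZ} are the case $D^2=TM$ of the next two statements.

\begin{theorem}\label{main}
Let $g_1,g_2$ be sub-Riemannian metrics on a bracket-generating distribution $D$, and let $q_0$ be a stable point. The metrics are projectively equivalent near $q_0$ if and only if they form a generalized Levi-Civita pair near $q_0$. If they do and $D^r=TM$, then $T\cF_i=D_i^r$ for all $i$.
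\end{theorem}

\begin{theorem}\label{affine}
Let $g_1,g_2$ be as above and let $q_0$ be any point. The metrics are affinely equivalent near $q_0$ if and only if $q_0$ is stable and they form a generalized Levi-Civita pair near $q_0$ with all $\mu_i$ constant. Again $T\cF_i=D_i^r$ if $D^r=TM$.
\end{theorem}

In Theorem \ref{affine} the weights $\gamma_i$ are constant. Hence a metric with an affinely equivalent partner other than its constant multiples is locally a product. The conformal case gives the following.

\begin{Coro}[Weyl's theorem]\label{weyl}
On a connected manifold of dimension at least $2$, conformal and projectively equivalent sub-Riemannian metrics differ by a constant factor.
\end{Coro}

\begin{proof}
Here $k=1$, and $m_1>1$ because $D$ is bracket generating. By Theorem \ref{main}, the conformal factor $\lambda_1=\mu_1^{-2}$ is locally constant.
\end{proof}

\subsection{Plan of the paper}
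In Section \ref{sec:orbital} we construct, following \cite{Z,JMZ19}, a map $\Phi$ that takes generic extremals of $g_1$ to extremals of $g_2$. The source of difficulty in the problem is that only the restriction of the covector $\Phi(p)$ to $D$ is known explicitly.

In Section \ref{sec:integrals} we apply the construction of Matveev and Topalov to $\Phi$. Their operator cannot be computed in our setting. Our first observation is that the known part of $\Phi$ determines a subquotient of this operator, and that the eigenvalues of a subquotient are still first integrals. This gives all of Levi-Civita's integrals, together with the constancy of $\mu_i$ for $m_i>1$. In Section \ref{sec:commute} we deduce that the Hamiltonians $K_i$ of the future factors Poisson commute.

It remains to see that the Lie algebras generated by the different $D_i$ are pointwise independent, which is done in Section \ref{sec:split}. Our second observation is that, for $m_i>1$, a rescaling of $\Phi$ commutes with the flow of $\vec K_i$. This forces $\Phi$ to act by a scalar on all brackets of $D_i$, and the scalars for different $i$ are distinct. Section \ref{sec:end} reads off the normal form and proves the converse and the affine statement. Section \ref{sec:compare} compares the argument with that of \cite{SZ}.

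\subsection{Use of AI tools}
The proofs and the text of this paper were produced by the AI assistant Claude (Anthropic).

\section{Ample covectors and orbital equivalence}\label{sec:orbital}

\subsection{Notation}
Let $\pi\colon T^*M\to M$ be the projection, $\theta$ the Liouville form and $\sigma=d\theta$. Our conventions are $\iota_{\vec F}\sigma=-dF$ and $\{F,G\}=\vec F(G)=\sigma(\vec F,\vec G)$. Functions on $M$ are also regarded as functions on $T^*M$. A vector $\xi$ tangent to a fiber $T_q^*M$ is called \emph{vertical} and is identified with an element of $T_q^*M$. Then
\begin{equation}\label{vertical}
\sigma(\xi,y)=\langle\xi,\pi_*y\rangle\quad\text{for every tangent vector }y\text{ at the same point}.
\end{equation}
If $F$ is a quadratic form on each fiber and $\delta_\rho(p)=\rho p$ with a constant $\rho>0$, then
\begin{equation}\label{scaling}
d\delta_\rho(\vec F)=\rho^{-1}\vec F\circ\delta_\rho .
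\end{equation}

We recall the standard description of extremals \cite{ABB}. Let $\{X_\alpha\}$ be a local $g$-orthonormal frame of $D$, and let $c$ be a curve with $\dot c=\sum w_\alpha(t)X_\alpha$. Consider the linear differential equation for $p(t)\in T^*_{c(t)}M$ given by
\begin{equation}\label{adjoint}
\frac d{dt}\langle p,Y\rangle=\sum_\alpha w_\alpha\langle p,[X_\alpha,Y]\rangle
\quad\text{for all vector fields }Y.
\end{equation}
The \emph{normal lifts} of $c$, that is, the trajectories of $\vec h$ over $c$, are its solutions with $\langle p,X_\alpha\rangle=w_\alpha$ for all $\alpha$. The \emph{abnormal lifts} are its nonzero solutions with $p|_D=0$. The latter depend neither on the metric nor on the parametrization of $c$.

\subsection{Ample covectors}
\begin{Def}
A covector $p$ with $h(p)>0$ is \emph{ample} if the differentials at $p$ of the functions $\vec h^{\,r}\varphi$, where $\varphi\in C^\infty(M)$ and $r\ge0$, span $T_p^*(T^*M)$.
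\end{Def}

The Hamiltonian field of $\vec h^{\,r}\varphi$ is $(\ad\vec h)^r\vec\varphi$, and the fields $\vec\varphi$ span the vertical distribution. So the condition says that the vertical fields and their iterated brackets with $\vec h$ span $T_p(T^*M)$, which is the definition used in \cite[Section 2]{JMZ19}. The ample covectors form an open subset of $T^*M$, invariant under all $\delta_\rho$.

\begin{theorem}[{Agrachev--Barilari--Rizzi \cite[Proposition 5.23]{ABR}; see also \cite[Theorem 2.10]{JMZ19}}]\label{dense}
For any sub-Riemannian metric on a bracket-generating distribution and any point $q$, the ample covectors are dense in $T_q^*M$.
\end{theorem}

\begin{Lemma}\label{ample}
\begin{enumerate}
\item If $p$ is ample, then for every small $\varepsilon>0$ the geodesic $c_p(t)=\pi(e^{t\vec h}p)$, $0\le t\le\varepsilon$, has no abnormal lift and only one normal lift.
\item A vertical vector field on the set of ample covectors that commutes with $\vec h$ is zero.
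\end{enumerate}
\end{Lemma}

\begin{proof}
(1) If $\eta(t)$ is an abnormal lift, then all covectors $p+s\eta(0)$ generate the geodesic $c_p$. The value of $\vec h^{\,r}\varphi$ at such a covector is the $r$th derivative of $\varphi\circ c_p$ at $0$, so it does not depend on $s$. Ampleness gives $\eta(0)=0$, a contradiction. Two distinct normal lifts would differ by an abnormal lift.

(2) Such a field $\eta$ satisfies $\eta(\vec h^{\,r}\varphi)=\vec h^{\,r}(\eta\varphi)=0$ for all $r$ and $\varphi$.
\end{proof}

\subsection{The orbital map}
From here through Subsection \ref{ss:normal} we replace $M$ by a connected neighborhood of $q_0$ on which $g_1,g_2$ are projectively equivalent and all points are stable. Let $h_1,h_2$ be the Hamiltonians, let $\cA$ be the set of covectors ample for $g_1$, and put $\cH=\cA\cap\{h_1=1/2\}$. We write $p^\sharp\in D$ for the vector $g_1$-dual to $p|_D$, and we abbreviate
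\[
v=p^\sharp=\pi_*\vec h_1(p),\qquad a=\sqrt{g_2(v,v)} .
\]
The next statement is essentially \cite[Proposition 3.4]{JMZ19}. We include a proof.

\begin{Prop}\label{orbital}
There is a smooth map $\Phi\colon\cH\to\{h_2=1/2\}$ with $\pi\circ\Phi=\pi$ such that
\begin{equation}\label{Phi}
d\Phi(\vec h_1)=a\,\vec h_2\circ\Phi,\qquad \Phi(p)^\sharp=Sv/a .
\end{equation}
\end{Prop}

\begin{proof}
Let $p\in\cH$. The $g_1$-geodesic $c_p|_{[0,\varepsilon]}$ is not abnormal, so it becomes a normal geodesic of $g_2$ when parametrized by $g_2$-arclength. Let $\bar p(t)$ be a corresponding normal lift, written in the original parameter $t$. If $\dot c_p=\sum w_\alpha X_\alpha$ in a $g_2$-orthonormal frame, then $\bar p$ is a solution of \eqref{adjoint} such that
\[
\langle\bar p(t),X_\alpha\rangle=w_\alpha(t)/|w(t)|\qquad\text{for all }\alpha\text{ and all }t\in[0,\varepsilon].
\]
Since \eqref{adjoint} is linear, these conditions form a family of inhomogeneous linear equations for $\bar p(0)$, with coefficients smooth in $p$. A nonzero solution of the homogeneous system would give an abnormal lift. Hence the solution $\Phi(p):=\bar p(0)$ is unique, and it does not depend on $\varepsilon$. Moreover, some $\dim M$ of the equations are independent at $p$, and therefore near $p$, so $\Phi$ is smooth by Cramer's rule.

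Uniqueness gives $\Phi(e^{t\vec h_1}p)=\bar p(t)$ for small $t\ge0$, which implies the first identity in \eqref{Phi}. The second one says that $\bar p(0)|_D=g_2(v/a,\cdot)$.
\end{proof}

\section{First integrals from two symplectic forms}\label{sec:integrals}

We solve the first formula of \eqref{LC2} for the $\mu_i$ and take the result as a definition:
\begin{equation}\label{mu}
P=(\lambda_1\cdots\lambda_k)^{1/(k+1)},\qquad \mu_i=P/\lambda_i,
\qquad\text{so that}\quad \mu_1\cdots\mu_k=1/P .
\end{equation}
The functions $\mu_i$ are positive and pairwise distinct at every point. They are the eigenvalues of $L=PS^{-1}$. Let $v_i$ be the $D_i$-component of $v$. For $s\in\R$ put
\[
E_i=\tfrac12g_1(v_i,v_i),\qquad \kappa_i(s)=\prod_{l\ne i}(s-\mu_l),\qquad
I_s=\sum_i\kappa_i(s)E_i .
\]
Thus $h_1=\sum E_i$ and $h_2=\sum E_i/\lambda_i$. For $D=TM$ the $I_s$ are Levi-Civita's integrals.

\begin{Prop}\label{integrals}
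\begin{enumerate}
\item The function $f=a/P$ is constant along the trajectories of $\vec h_1$ in $\cH$.
\item $\{h_1,I_s\}=0$ for all $s$.
\item If $m_i>1$, then $\mu_i$ is constant.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Step 1: an invariant operator} (this step is taken from \cite{MT,TM}). The forms $\sigma|_\cH$ and $\Phi^*\sigma$ are closed. The field $\vec h_1$ spans the kernel of the first. It lies in the kernel of the second, because $\iota_{\vec h_1}\Phi^*\sigma=-a\,d(h_2\circ\Phi)=0$. By Cartan's formula, the flow of $\vec h_1$ preserves both forms. Define an operator $R_p$ on the symplectic space $T_p\cH/\R\vec h_1$ by
\[
\sigma(R_px,y)=(\Phi^*\sigma)(x,y).
\]
The linearized flow conjugates these operators, so the spectrum of $R_p$ is the same finite set at all points of a trajectory.

\emph{Step 2: a computable subquotient.} Let $q=\pi(p)$. The vertical vectors tangent to $\cH$ at $p$ form the annihilator $v^\circ\subset T_q^*M$ of $v$. This space embeds in $T_p\cH/\R\vec h_1$. Since $\pi_*\vec h_2(\Phi(p))=v/a$, the vertical vectors tangent to $\{h_2=1/2\}$ at $\Phi(p)$ form the same space $v^\circ$. So $d\Phi$ restricts to an endomorphism of $v^\circ$. For $\xi\in v^\circ$ and $y\in T_p\cH$, formula \eqref{vertical} gives $(\Phi^*\sigma)(\xi,y)=\langle d\Phi(\xi),\pi_*y\rangle$. Therefore $R_p$ preserves $v^\circ$ and coincides there with $d\Phi$.

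The map $\xi\mapsto\xi^\sharp$ sends $v^\circ$ onto the $g_1$-orthogonal complement $v^\perp$ of $v$ in $D(q)$. Differentiating the second identity of \eqref{Phi} along the fiber, we get $(R_p\xi)^\sharp=B\xi^\sharp$, where
\[
Bw=\frac1a\Bigl(Sw-\frac{g_1(Sv,w)}{a^2}\,Sv\Bigr),\qquad w\in v^\perp .
\]
Thus $B\colon v^\perp\to v^\perp$ is a quotient of a restriction of $R_p$, and its eigenvalues are eigenvalues of $R_p$.

\emph{Step 3: the eigenvalues.} Let $\Pi\colon D(q)\to v^\perp$ be the $g_1$-orthogonal projection. The operator $C=\Pi L|_{v^\perp}$ is symmetric and positive definite. Since $LS=P\,\mathrm{Id}$ and $\Pi v=0$, we have $CBw=w/f$, that is, $B^{-1}=fC$. Cramer's rule in an orthonormal basis containing $v$ gives
\[
\det(s-C)=\det(s-L)\;g_1\bigl((s-L)^{-1}v,v\bigr)=2I_s(p)\prod_i(s-\mu_i)^{m_i-1}.
\]
Let $s_1\le\dots\le s_{k-1}$ be the roots of the monic polynomial $s\mapsto2I_s(p)$. They are positive and continuous in $p$. The eigenvalues of $B^{-1}$ are the numbers $fs_l$, together with the numbers $f\mu_i$ for which $m_i>1$. Along a trajectory each of them is continuous and, by Steps 1 and 2, takes finitely many values. So each of them is constant. By \eqref{mu},
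\[
s_1\cdots s_{k-1}=\sum_i2E_i\prod_{l\ne i}\mu_l=P^{-2}\sum_i2\lambda_iE_i=f^2 .
\]
Hence $f^{k+1}=\prod_l(fs_l)$ is constant along the trajectory, which proves (1).

It follows that the $s_l$, and the $\mu_i$ with $m_i>1$, are constant along trajectories as well. Thus $\{h_1,I_s\}$ vanishes on $\cH$, and so does $\{h_1,\mu_i\}=d\mu_i(v)$ if $m_i>1$. By homogeneity and Theorem \ref{dense}, these functions vanish on $T^*M$. This proves (2), and also (3), because $D$ is bracket generating and $M$ is connected.
\end{proof}

Rescaling $\Phi$ by the integral $f$ makes its known part linear.

\begin{Coro}\label{cor:Psi}
There is a local diffeomorphism $\Psi\colon\cA\to T^*M$ with $\pi\circ\Psi=\pi$ such that
\begin{equation}\label{Psi}
d\Psi(\vec h_1)=P\,\vec h_2\circ\Psi,\qquad \Psi(p)|_{D_i}=\mu_i^{-1}\,p|_{D_i}\quad\text{for all }i.
\end{equation}
\end{Coro}

\begin{proof}
Put $\Psi(\rho p)=\rho f(p)\Phi(p)$ for $p\in\cH$ and $\rho>0$. Since $f$ is a first integral, \eqref{Psi} follows from \eqref{Phi} and \eqref{scaling}. By \eqref{Psi}, $\vec h_1^{\,r}\varphi=\bigl((P\vec h_2)^r\varphi\bigr)\circ\Psi$ for $\varphi\in C^\infty(M)$. A vector in the kernel of $d\Psi$ annihilates all these functions, so it is zero by ampleness.
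\end{proof}

\section{Commutation of the Hamiltonians of the eigendistributions}\label{sec:commute}

Define $\gamma_i$ by \eqref{LC2} and put
\[
K_i=\gamma_iE_i .
\]
This is the Hamiltonian of the metric $b_i:=\gamma_i^{-1}g_1|_{D_i}$ on $D_i$, and $\pi_*\vec K_i=\gamma_iv_i$. We begin with a form of the classical identity behind St\"ackel's separation of variables. It does not use projective equivalence, and it will serve for both implications of Theorem \ref{main}.

\begin{Lemma}\label{stackel}
There are functions $\beta_i$ on $T^*M$ such that the fields $W_i=\gamma_i^{-1}\vec K_i+\beta_i\vec\mu_i$ satisfy
\[
\vec h_1=\sum_iW_i,\qquad \vec I_s=\sum_i\kappa_i(s)W_i .
\]
\end{Lemma}

\begin{proof}
Regard $h_1=\sum K_j/\gamma_j$ and $I_s=\sum\kappa_j(s)K_j/\gamma_j$ as expressions in $2k$ independent variables $K_j,\mu_j$. Neither $\kappa_i(s)$ nor
\[
I_s-\kappa_i(s)h_1=\sum_{j\ne i}\pm K_j\prod_{l\ne i,j}\frac{s-\mu_l}{|\mu_l-\mu_j|}
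\]
contains $K_i$ or $\mu_i$; here $\pm$ is the constant sign of $\mu_j-\mu_i$. So the partial derivatives of $I_s$ in $K_i$ and $\mu_i$ are $\kappa_i(s)$ times those of $h_1$. Apply the chain rule, with $\beta_i=\partial h_1/\partial\mu_i$.
\end{proof}

\begin{Prop}\label{commute}
For $i\ne j$ we have
\[
d\mu_j|_{D_i}=0,\qquad \{K_i,K_j\}=0,\qquad [D_i,D_j]\subset D_i\oplus D_j .
\]
\end{Prop}

\begin{proof}
Take $p\in T_q^*M$ with $0\ne v\in D_i$. For $l\ne i$, both $E_l$ and $dE_l$ vanish at $p$. Hence at $p$
\[
0=\{h_1,I_s\}=\{E_i,\kappa_i(s)E_i\}=E_i\cdot d\kappa_i(s)(v).
\]
For $s=\mu_j(q)$ the last factor is $-d\mu_j(v)\prod_{l\ne i,j}(\mu_j-\mu_l)$. This proves the first assertion, which can also be written as $\{K_i,\mu_j\}=0$.

It follows that $\sigma(W_j,W_i)=\{K_j,K_i\}/(\gamma_i\gamma_j)$. By Lemma \ref{stackel},
\[
0=\{h_1,I_s\}=\sum_{i,j}\kappa_i(s)\,\sigma(W_j,W_i).
\]
Setting $s=\mu_i(q)$ on each fiber $T_q^*M$, we obtain for every $i$
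\begin{equation}\label{rel1}
\sum_{j\ne i}\gamma_j^{-1}\{K_j,K_i\}=0 .
\end{equation}
Now interchange $g_1$ and $g_2$. By \eqref{mu}, this replaces $\mu_j$, $\gamma_j$, $E_j$, $K_j$ by
\[
\mu_j^{-1},\qquad P\mu_j^{2-k}\gamma_j,\qquad P^{-1}\mu_jE_j,\qquad \mu_j^{3-k}K_j ,
\]
respectively. By the first assertion, $\{\mu_j^{3-k}K_j,\mu_i^{3-k}K_i\}=(\mu_i\mu_j)^{3-k}\{K_j,K_i\}$ for $j\ne i$. So \eqref{rel1} for the pair $(g_2,g_1)$ reads
\begin{equation}\label{rel2}
\sum_{j\ne i}\mu_j\gamma_j^{-1}\{K_j,K_i\}=0 .
\end{equation}

Choose local $b_i$-orthonormal frames $\{X_\alpha\}_{\alpha\in V_i}$ of the $D_i$, complete their union to a frame of $TM$, and use the fiber coordinates $u_\alpha=\langle p,X_\alpha\rangle$. Then $K_i=\frac12\sum_{\alpha\in V_i}u_\alpha^2$ and
\begin{equation}\label{cubic}
\{K_j,K_i\}=\sum_{\alpha\in V_j,\ \alpha'\in V_i}u_\alpha u_{\alpha'}\,\langle p,[X_\alpha,X_{\alpha'}]\rangle .
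\end{equation}
Every monomial of this cubic contains a variable from $V_i$ and a variable from $V_j$. For fixed $i$, a given monomial therefore occurs for at most two values of $j\ne i$. As the $\mu_j$ are distinct, the two equations \eqref{rel1} and \eqref{rel2} force its coefficients to vanish. Hence $\{K_j,K_i\}=0$.

Finally, for $\alpha''\notin V_i\cup V_j$, the coefficient of $u_\alpha u_{\alpha'}u_{\alpha''}$ in \eqref{cubic} is the $X_{\alpha''}$-component of $[X_\alpha,X_{\alpha'}]$. So this component is zero, which is the third assertion.
\end{proof}

\section{Splitting of the tangent bundle}\label{sec:split}

Let $\ff_i$ be the Lie algebra generated by the space $\Gamma(D_i)$ of sections of $D_i$, and let $F_i(q)\subset T_qM$ be the space of values of its elements at $q$. The functions $\dim F_i$ are lower semicontinuous, so they are all locally constant on an open dense set $\Omega\subset M$. Near each point of $\Omega$, every $F_i$ is an involutive distribution.

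\begin{Lemma}\label{Lie}
Every partial sum of $\ff_1,\dots,\ff_k$ is a Lie algebra. In particular, $\sum_iF_i(q)=T_qM$ for all $q$.
\end{Lemma}

\begin{proof}
By the Jacobi identity, a vector space of vector fields that is invariant under $\ad\Gamma(D_i)$ is invariant under $\ad\ff_i$. By Proposition \ref{commute} this applies to $\ff_i+\Gamma(D_j)$, so $[\ff_i,\Gamma(D_j)]\subset\ff_i+\Gamma(D_j)$. Consequently $\ff_i+\ff_j$ is invariant under $\ad\Gamma(D_j)$, and hence under $\ad\ff_j$. Thus $[\ff_i,\ff_j]\subset\ff_i+\ff_j$. The last statement holds because the Lie algebra $\sum\ff_i$ contains $\Gamma(D)$.
\end{proof}

The key point is that the second formula of \eqref{Psi} extends from $D_i$ to $F_i$.

\begin{Lemma}\label{key}
If $q\in\Omega$ and $p\in\cA\cap T_q^*M$, then $\Psi(p)|_{F_i(q)}=\mu_i^{-1}\,p|_{F_i(q)}$ for all $i$.
\end{Lemma}

\begin{proof}
If $m_i=1$, then $F_i=D_i$ and there is nothing to prove. Let $m_i>1$, so that $\mu_i$ is constant. By Proposition \ref{commute}, $K_i$ then Poisson commutes with all $K_j$ and all $\mu_j$. It therefore commutes with $h_1$, $h_2$ and $P$, which are functions of these. So $\vec K_i$ commutes with the fields $\vec h_1$ and $P\vec h_2$. Since $\Psi^*(P\vec h_2)=\vec h_1$, the field
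\[
\vec K_i-\mu_i\,\Psi^*\vec K_i
\]
on $\cA$ commutes with $\vec h_1$. It is vertical, because both terms project to $\gamma_iv_i$ by \eqref{Psi}. By Lemma \ref{ample}(2), it is zero. In view of \eqref{scaling}, this means that the map $\mu_i\Psi$ takes $\vec K_i$ to $\vec K_i$. This map preserves the fibers, so the trajectories of $\vec K_i$ through $p$ and through $\mu_i\Psi(p)$ have the same projection to $M$ for small times.

Let $N$ be a local leaf of $F_i$ through $q$. On $N$ the distribution $D_i$ is bracket generating and carries the metric $b_i$. Take coordinates $(x,y)$ in which the leaves of $F_i$ are the sets $y=\mathrm{const}$. Then $K_i$ does not involve the momenta $p_y$. So along a trajectory of $\vec K_i$ starting over $q$, the coordinate $y$ is constant and $(x,p_x)$ solves the Hamiltonian system of $(N,D_i,b_i)$. The two trajectories above, restricted to $TN$, are therefore normal lifts of one curve in $N$.

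If $p|_{T_qN}$ is ample for $(N,D_i,b_i)$, these lifts coincide by Lemma \ref{ample}(1). That is, $p$ and $\mu_i\Psi(p)$ agree on $T_qN=F_i(q)$. By Theorem \ref{dense} applied to $N$, such $p$ are dense in the open subset $\cA\cap T_q^*M$ of $T_q^*M$. The lemma follows by continuity.
\end{proof}

\begin{Prop}\label{split}
The $F_i$ are distributions on the whole of $M$, we have $TM=F_1\oplus\dots\oplus F_k$, and every partial sum of the $F_i$ is involutive.
\end{Prop}

\begin{proof}
Let $q\in\Omega$, and suppose that $\sum Y_i=0$ with $Y_i\in F_i(q)$. By Lemma \ref{key},
\[
0=\Bigl\langle\Psi(p),\sum_iY_i\Bigr\rangle=\Bigl\langle p,\sum_i\mu_i^{-1}Y_i\Bigr\rangle
\]
for a dense set of $p\in T_q^*M$. Hence $\sum\mu_i^{-1}Y_i=0$. Repeating the argument, we get $\sum\mu_i^{-r}Y_i=0$ for all $r\ge0$. The $\mu_i(q)$ are distinct, so all $Y_i$ vanish by Vandermonde's determinant.

Thus $\sum\dim F_i\le\dim M$ on $\Omega$, and by lower semicontinuity on all of $M$. Together with Lemma \ref{Lie}, this shows that $T_qM=\bigoplus F_i(q)$ for every $q$. Lower semicontinuous integer-valued functions with constant sum are locally constant, so each $F_i$ is a distribution. Involutivity follows from Lemma \ref{Lie}.
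\end{proof}

\section{Completing the proofs of Theorems \ref{main} and \ref{affine}}\label{sec:end}

\subsection{The normal form}\label{ss:normal}
By Proposition \ref{split} and the Frobenius theorem, there are submersions $x_i$ near $q_0$ with $\ker dx_i=\bigoplus_{j\ne i}F_j$. Together they identify a neighborhood of $q_0$ with a product of balls $M_1\times\dots\times M_k$, in which $F_i$ is tangent to the $i$th factor. A function annihilated by $D_j$ is annihilated by $\ff_j$, so it does not depend on $x_j$. In particular, Proposition \ref{commute} shows that $\mu_i$ is a function on $M_i$. It is constant if $m_i>1$, by Proposition \ref{integrals}.

Let $p_i$ be the momenta conjugate to $x_i$. Since $D_i\subset F_i$, we have $K_i=K_i(x,p_i)$. For $j\ne i$,
\[
0=\{K_j,K_i\}=\frac{\partial K_j}{\partial p_j}\cdot\frac{\partial K_i}{\partial x_j}
-\frac{\partial K_j}{\partial x_i}\cdot\frac{\partial K_i}{\partial p_i}.
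\]
The first term is linear in $p_j$ and the second is quadratic, so each vanishes. As $p_j$ varies, the vector $\partial K_j/\partial p_j=\gamma_jv_j$ runs through $D_j$. Hence, for fixed $p_i$, the function $K_i(\cdot,p_i)$ is annihilated by $D_j$ and does not depend on $x_j$.

So $K_i$ is a function on $T^*M_i$. This quadratic form determines $D_i$, as the annihilator of its kernel, and it determines $b_i$. Therefore both come from $M_i$, and $D_i$ is bracket generating there by the definition of $F_i$. Formulas \eqref{LC1} and \eqref{LC2} hold by the definitions of $b_i$, $\gamma_i$ and $\mu_i$. Thus $g_1,g_2$ form a generalized Levi-Civita pair.

For any such pair, vector fields coming from different factors commute. Hence $D^r=\bigoplus D_i^r$ with $D_i^r\subset T\cF_i$, and $D^r=TM$ implies $T\cF_i=D_i^r$.

\subsection{The converse}\label{ss:converse}
This implication is \cite[Proposition 5.5]{JMZ19}; Lemma \ref{stackel} gives a quick proof. Let $g_1,g_2$ be a generalized Levi-Civita pair. Its functions $\mu_i$ satisfy \eqref{mu}. Both $K_i$ and $\mu_i$ are functions on $T^*M_i$, so $W_i$ is tangent to the $i$th factor of $T^*M=\prod T^*M_i$. Let $\theta_i$ be the Liouville form of this factor, and consider the diffeomorphism
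\[
\Psi(p_1,\dots,p_k)=(p_1/\mu_1,\dots,p_k/\mu_k).
\]
We have $d\mu_i\wedge\theta_i=0$, because either $\mu_i$ is constant or $\dim M_i=1$. Hence $\Psi^*\sigma=\sum\mu_i^{-1}d\theta_i$. Next, $\kappa_i(0)=(-1)^{k-1}/(P\mu_i)$, so
\[
G:=h_2\circ\Psi=\sum_i\frac{E_i}{P\mu_i}=(-1)^{k-1}I_0 .
\]
Lemma \ref{stackel} gives $P\vec G=\sum\mu_i^{-1}W_i$. Therefore
\[
\iota_{\vec h_1}\Psi^*\sigma=\sum_i\mu_i^{-1}\iota_{W_i}\sigma=P\,\iota_{\vec G}\sigma=-P\,d(h_2\circ\Psi),
\]
that is, $d\Psi(\vec h_1)=P\,\vec h_2\circ\Psi$. Since $\Psi$ preserves the fibers, the normal geodesics of the two metrics coincide up to the change of time $d\tau=P\,dt$. The abnormal geodesics are common to both metrics. Theorem \ref{main} is proved. \qed

\subsection{The affine case}
If all $\mu_i$ are constant, then so is $P$, and the change of time in Subsection \ref{ss:converse} is affine.

Conversely, let $g_1,g_2$ be affinely equivalent on a connected neighborhood $U$ of $q_0$. We first work near a stable point of $U$. For $p\in\cH$, an affine reparametrization of $c_p$ is a geodesic of $g_2$. It is normal by Lemma \ref{ample}(1), so it has constant $g_2$-speed. Thus $a$ is constant along the trajectories in $\cH$, and so is $P=a/f$ by Proposition \ref{integrals}. By Theorem \ref{dense}, $dP|_D=0$, so $P$ is constant. The functions $\mu_i$ depend on separate variables and have product $1/P$. Hence they are constant, and so are the $\lambda_i$.

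The coefficients of the characteristic polynomial of $S$ are smooth on $U$, and we have just seen that their differentials vanish on the dense set of stable points. So they are constant on $U$. In particular $q_0$ is stable, and the previous paragraph applies at $q_0$. With Theorem \ref{main}, this proves Theorem \ref{affine}. \qed

\section{Comparison with the proof of Sinkule and Zelenko}\label{sec:compare}

Both proofs start from Theorem \ref{dense} and the orbital map. In \cite{SZ}, the unknown components of this map are studied through the fundamental algebraic system of \cite{JMZ19}. Frames indexed by graphs are introduced in order to isolate single structure functions in the minors of this system. That proof also imports from \cite{JMZ19} the first divisibility condition and the decomposition of the Tanaka symbol. None of these tools is used above.

Proposition \ref{integrals} replaces the divisibility condition and \cite[Appendix D]{SZ}, and it already contains Corollary \ref{weyl}. Proposition \ref{commute} and Lemma \ref{key} replace the graph calculus of \cite[Sections 3--9]{SZ}. The comparison of degrees in Subsection \ref{ss:normal} replaces the rotation of frames in \cite[Section 10]{SZ}. Two elementary steps have step $2$ counterparts in \cite{SZ}: the use of the Jacobi identity in Lemma \ref{Lie}, and the semicontinuity argument in Proposition \ref{split}.

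The restriction on the step disappears because brackets of $D_i$ are never examined one length at a time. Lemma \ref{key} reaches all of them at once, through the uniqueness of the normal lift of a generic geodesic in a leaf.

\end{document}
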